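\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{obs}[teo]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\renewcommand{\epsilon}{\varepsilon}

\title[A conservative expansive diffeomorphism]{A Conservative Expansive Diffeomorphism of a Simply Connected Four-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a closed simply connected four-manifold with a $C^\infty$ expansive diffeomorphism that preserves a smooth volume, is Bernoulli, and has non-zero Lyapunov exponents and a dense set of hyperbolic periodic points. Four is the least dimension in which this can happen. The map is a smooth model of a linear map lifted to a branched covering of a product of two spheres.
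\end{abstract}

\section*{Introduction}

A homeomorphism of a compact metric space is \emph{expansive} if, for some $\delta>0$, the iterates of any two distinct points are more than $\delta$ apart at some time. It is an old problem to decide which closed manifolds carry such maps. The classification theorems available under a recurrence hypothesis all force the fundamental group to be infinite. By Hiraide \cite{Hir} and Lewowicz \cite{Lew}, expansive homeomorphisms of surfaces are conjugate to Anosov or pseudo-Anosov maps, and the two-sphere has none. In dimension three, Vieitez proved that the manifold is a torus if topologically hyperbolic periodic points are dense \cite{V96}, or if the map is a $C^{1+\theta}$ diffeomorphism with no wandering points \cite{V02}. Artigue, Brum and Potrie \cite{ABP} extended the first of these results to all higher dimensions, provided that some periodic point has codimension one.

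The picture for flows is similar. Paternain \cite{Pa} showed that a closed three-manifold with an expansive flow, in the sense of Bowen and Walters \cite{BW}, has a fundamental group of exponential growth. Artigue \cite{Ar} found that this obstruction disappears if equilibrium points are allowed. Starting from a sphere with cone points, he built transitive flows on the three-sphere that are expansive in Komuro's sense.

It remains to know whether recurrence and expansivity can coexist on a simply connected manifold without the help of equilibria. For Anosov diffeomorphisms this is a long-standing question. The standard transitive expansive maps in higher dimension are products of Anosov and pseudo-Anosov maps, and their lifts to branched coverings. All of these live on manifolds with infinite fundamental group. We know of no published transitive example on a simply connected closed manifold, even among homeomorphisms. Here we give one that is smooth and conservative.

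\begin{main}
There are a closed simply connected smooth four-manifold $X$, a smooth volume form on $X$, and a $C^\infty$ volume-preserving diffeomorphism $g\colon X\to X$ such that:
\begin{enumerate}
\item $g$ is expansive and topologically mixing;
\item the hyperbolic periodic points of $g$ are dense;
\item with respect to volume, $g$ is Bernoulli and its Lyapunov exponents are non-zero.
\end{enumerate}
\end{main}

By \cite{Hir,Lew,V02} there is no such example in dimension two or three. The theorem also shows that, without the codimension one hypothesis of \cite{ABP}, one cannot even conclude that the fundamental group is non-trivial.

We describe the construction together with the plan of the article. A hyperbolic toral automorphism induces a map of the sphere which fails to be expansive because of its four one-prong singularities. A product of two such spheres has eight one-prong lines. Branching over these lines restores expansivity, but branching of uniform order makes the fundamental group infinite. In Section~\ref{secPhase} we first split each line into several components, and then branch over them with the coprime orders $5$ and $7$. In Section~\ref{secTopo} we show that a suitable distribution of these orders gives a simply connected manifold. In Section~\ref{secLift} we lift the linear map and prove that the lift is expansive. In Section~\ref{secSmooth} we conjugate it to a smooth conservative map, whose ergodic properties are obtained in Section~\ref{secDyn}.

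Several ideas are borrowed. The use of coverings of tori branched along invariant subtori goes back, as far as we recall, to Gromov \cite{Gr}. Simply connected surfaces with fibers whose components are all multiple, but with coprime multiplicities, were introduced by Campana \cite{Ca}. Smooth models of pseudo-Anosov maps are due to Gerber and Katok \cite{GK}. Our smoothing uses monotone shears and quadratic forms in the manner of Lewowicz \cite{Le80} and Wojtkowski \cite{Wo}.

\section{The phase space}
\label{secPhase}

The manifold $X$ is obtained from a product of two spheres by three successive branched coverings. The first is studied in Section~\ref{secConic} and the other two in Section~\ref{secOrders}. In Section~\ref{secModels} we describe $X$ locally.

\subsection{A surface with two conic bundles}
\label{secConic}

Let $E=\C/(\Z+i\Z)$ and let $P=E/\{\pm1\}$, a Riemann sphere. A point of $P$ is denoted by either of its representatives in $E$. Put $Q=P\times P$. Thus $Q=E^2/G$, where $G$ is the group of sign changes of the coordinates $(z,w)$. Let $a_1,\dots,a_4$ be the solutions of $2a=0$ in $E$. The eight lines $z=a_i$ and $w=a_j$ of $Q$ are called \emph{mirrors}.

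Fix points $c,b_0,b_1,b_2\in E$ whose orders are four different odd primes. Since $2c\neq0$, the map $t\mapsto(t,t+c)$ embeds $E$ in $Q$ as a smooth curve $\Gamma$ of bidegree $(2,2)$. This curve is tangent to the mirror $z=a_i$ at $(a_i,a_i+c)$ and to the mirror $w=a_j$ at $(a_j+c,a_j)$. It is transverse to all other vertical and horizontal lines. Define
\[
\Sigma=\Gamma\cup(\text{the mirrors})\cup\{z=b_1\}\cup\{z=b_2\}\cup\{w=b_0\}.
\]
By the choice of the orders, at most two of these curves pass through any point, and they cross transversally except at the eight tangency points.

Let $Y_1\to Q$ be the double covering branched along $\Gamma$. It is a smooth surface. Each of the maps $z,w\colon Y_1\to P$ is a conic bundle whose singular fibers lie over the four points $a_i$. Each singular fiber consists of two smooth rational curves crossing once. Call them $V_i^\pm$ for the fiber $z=a_i$, and $H_j^\pm$ for the fiber $w=a_j$. The covering involution exchanges the signs.

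The curve $V_i^+$ meets exactly one of $H_j^+$ and $H_j^-$. Put $\epsilon_{ij}=1$ in the first case and $\epsilon_{ij}=-1$ in the second. There are sixteen ways of labelling the curves $H_j^\pm$, and a given row of $(\epsilon_{ij})$ is constant for only two of them. We choose a labelling for which \emph{no row is constant}.

\begin{lemma}
\label{lemRel}
For each $j$ the divisor $2(H_j^+-H_j^-)+\sum_i\epsilon_{ij}(V_i^+-V_i^-)$ is principal.
\end{lemma}

\begin{proof}
Contracting one component of each singular fiber of $z$ gives a ruled rational surface. So the Picard group of $Y_1$ is free of rank six. The classes $v_i=V_i^+-V_i^-$ satisfy $v_i\cdot v_k=-4\delta_{ik}$ and are orthogonal to the fibers of $z$ and $w$. Together with these two fibers they form a basis over $\mathbb Q$. The class $H_j^+-H_j^-$ is orthogonal to both fibers and has product $2\epsilon_{ij}$ with $v_i$. Hence the divisor in the statement is orthogonal to the whole basis.
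\end{proof}

\subsection{The branching orders}
\label{secOrders}

Let $B\to P$ be the double covering branched at $b_1$ and $b_2$, so that $B$ is again a sphere. Let $Y\to B$ be the pull-back of $z\colon Y_1\to P$. Then $Y$ is the smooth double covering of $Y_1$ branched along the fibers $z=b_1$ and $z=b_2$.

Each $a_i$ has two preimages $a_i',a_i''\in B$. Accordingly $V_i^\pm$ has two preimages $V_i'^\pm$ and $V_i''^\pm$ in $Y$. We keep the name $H_j^\pm$ for the preimage of $H_j^\pm$, and we write $H_0$ for the curve $w=b_0$ in $Y$. All these curves are smooth, and their union $D$ has normal crossings. We give them the following \emph{orders}:
\[
V_i'^+,\ V_i''^-,\ H_j^+:\ 5;\qquad\quad
V_i'^-,\ V_i''^+,\ H_j^-:\ 7;\qquad\quad
H_0:\ 35.
\]
The essential point is that the orders over $a_i'$ and over $a_i''$ are interchanged.

A \emph{meridian} of a curve is a loop bounding a small transverse disc. Given curves with orders on a surface, their \emph{orbifold group} is the fundamental group of the complement, modulo the relations $\mu^m=1$ for each meridian $\mu$ of a curve of order $m$. Let $\G$ be the orbifold group of $(Y,D)$.

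\begin{lemma}
\label{lemLocal}
A meridian of a curve of order $m$ has order $m$ in $\G$. At a crossing of curves of orders $m$ and $m'$, the two local meridians generate a subgroup $\Z/m\times\Z/m'$.
\end{lemma}

\begin{proof}
Pull the divisor of Lemma~\ref{lemRel} back to $Y$. Add to it the principal divisors $2(H_j^++H_j^--H_0)$ and $\sum_i\epsilon_{ij}(V_i'^++V_i'^--V_i''^+-V_i''^-)$. We obtain a rational function $U_j$ with divisor
\[
4H_j^+-2H_0+2\sum_i\epsilon_{ij}(V_i'^+-V_i''^-).
\]
The winding numbers of $U_1,\dots,U_4$ define a homomorphism $\G\to(\Z/5)^4$. It kills the meridians of the curves of order $7$. Up to non-zero scalars, it sends the meridian of $H_j^+$ to the $j$-th basis vector, those of $V_i'^+$ and $V_i''^-$ to the $i$-th row of $(\epsilon_{ij})$, and that of $H_0$ to $(1,1,1,1)$.

Two crossing curves with orders divisible by $5$ are always a curve $V$ and a curve $H$. Since no row is constant, their vectors are linearly independent. Exchanging the signs $+$ and $-$ gives a homomorphism $\G\to(\Z/7)^4$ with the same properties for the prime $7$. The product of the two homomorphisms is injective on each local group.
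\end{proof}

Let $X\to Y$ be the regular covering with group $\G$, branched along $D$. By Lemma~\ref{lemLocal} it is locally of the form $(x,y)\mapsto(x^m,y^{m'})$, so $X$ is a connected complex surface. Denote by $\pi\colon X\to Q$ the composition of the three coverings. It is an ordinary covering on the connected set $X^\circ=\pi^{-1}(Q\setminus\Sigma)$. The points of $X$ over singular points of $\Sigma$ are called \emph{vertices}.

\subsection{Local models}
\label{secModels}

Given a point of $Q$, choose a point of $\C^2$ above it. The functions $z$, $w$ and $w\pm z$, minus their values at that point, are called \emph{flat coordinates}. Near a mirror, the flat coordinate vanishing on it is defined on $Q$ only up to sign.

For $k\geq2$, let $\Pi_k$ be the plane with complex variable $x$ and flat coordinate $L=x^{k/2}$. It is a cone of angle $k\pi$. For odd $k$ the function $L$ is defined up to sign.

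\begin{prop}
\label{propModels}
Near each of its points, $X$ with its flat coordinates is isomorphic to a neighborhood of the origin in one of the following models:
\begin{enumerate}
\item[(a)] a product $\Pi_k\times\Pi_l$, with $k,l\in\{2,4,5,7,70\}$;
\item[(b)] the space $\C^2$ with variables $(x,y)$ and flat coordinates $\pm\zeta$ and $\omega$, where
\[
u=x^5,\qquad v=y^7,\qquad \zeta^2=uv,\qquad 2\omega=u+v.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Away from the tangency points, $Q$ has a chart whose axes contain the nearby part of $\Sigma$. Each of its two coordinates is $L^2$ if the axis is a mirror and $L$ otherwise, with $L$ flat. The covering extracts a root of each coordinate. The root has order $5$ or $7$ for a mirror, $35$ for $w=b_0$, and $2$ for the other curves of $\Sigma$. This gives (a).

At $(a_i,a_i+c)$ put $\zeta=z-a_i$ and $\omega=w-a_i-c$. Then $\Gamma$ has the equation $\omega^2=\zeta^2$. The two functions $u,v=\omega\pm\sqrt{\omega^2-\zeta^2}$ are coordinates on $Y$, and $D$ is $\{uv=0\}$ with orders $5$ and $7$. This gives (b). For a horizontal mirror, exchange $z$ and $w$.
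\end{proof}

We give $X$ and the models the singular flat metric, and the \emph{flat volume}, pulled back from $\C^2$. The dilations of $\C^2$ lift to each model. The \emph{singular curves} of a model, those lying over $\Sigma$, are invariant under dilations and meet only at the origin. Near a point of a singular curve which is not a vertex, the space is isometric to an orthogonal product $\Pi_k\times\C$.

\section{The topology of the phase space}
\label{secTopo}

We now prove that $X$ is compact and simply connected.

\begin{teo}
\label{teoFinite}
The group $\G$ is finite.
\end{teo}

\begin{proof}
\emph{Step 1: a fiber generates $\G$.} The map $Y\setminus D\to B$ is a locally trivial bundle over the complement of a finite set $\Delta\subset B$. We may take $\Delta$ to contain the points $a_i',a_i''$ and to avoid the two ramification points of $B\to P$. Let $F$ be a fiber of this bundle; it is a punctured sphere. By the homotopy sequence, the image of $\pi_1(F)$ in $\G$ is normal, and the quotient is a quotient of $\pi_1(B\setminus\Delta)$.

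All fibers of $Y\to B$ are reduced. So a small loop around a point of $\Delta$ is the projection of a meridian of any component of the fiber over that point. Around $a_i'$ and $a_i''$, its class in the quotient therefore has order dividing both $5$ and $7$. Around the other points of $\Delta$ it is trivial, because those fibers are not contained in $D$. Thus $\pi_1(F)\to\G$ is onto.

\emph{Step 2: the meridians of the curves $V$ are central.} Take for $F$ the fiber over the ramification point above $b_1$. Join $b_1$ to $a_i$ by a simple arc in $P$ whose interior avoids $b_2$ and the image of $\Delta$. Its two lifts to $B$ end at $a_i'$ and $a_i''$. Since $Y$ is a pull-back, they determine the \emph{same} vanishing cycle $\nu\subset F$. This circle cuts $F$ into two parts $F^+$ and $F^-$. Along the first lift $F^\pm$ degenerates to $V_i'^\pm$, and along the second to $V_i''^\pm$. Take the base point on $\nu$.

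Near the node of the fiber over $a_i'$, the map to $B$ is $(u,v)\mapsto uv$. Hence, for a suitable orientation, $\nu=\mu_+\mu_-^{-1}$, where $\mu_\pm$ are the commuting local meridians of $V_i'^\pm$. Moreover $\mu_\pm$ commutes with $\pi_1(F^\pm)$. Indeed, away from the crossings, the boundary of a tube around $V_i'^\pm$ is a product $F^\pm\times S^1$ whose second factor is $\mu_\pm$.

In $\G$ we have $\mu_+^5=\mu_-^7=1$. So $\nu^7=\mu_+^7$ commutes with the image of $\pi_1(F^+)$, and $\nu^5=\mu_-^{-5}$ commutes with the image of $\pi_1(F^-)$. Over $a_i''$ the orders are interchanged. The same argument then shows that $\nu^5$ commutes with the image of $\pi_1(F^+)$, and $\nu^7$ with that of $\pi_1(F^-)$.

It follows that $\nu$ commutes with both images. By Step~1 it is central. It satisfies $\nu^{35}=1$, and the meridians of $V_i'^\pm$ and $V_i''^\pm$ are powers of it. So the meridians of all the curves $V$ generate a finite central subgroup of $\G$.

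\emph{Step 3: the quotient is finite.} The quotient $\G_1$ by this subgroup is the orbifold group of $Y$ with the curves $H_j^\pm$ and $H_0$ only. It has index two in the orbifold group $\G_2$ of $Y_1$ with the corresponding curves and with the fibers $z=b_1$, $z=b_2$, both of order two.

A meridian of either of these two fibers lies outside $\G_1$. It commutes with the fundamental group of a nearby fiber, which generates $\G_1$ by Step~1. So it is central in $\G_2$, of order two. Dividing by these two elements leaves the orbifold group $\G_3$ of $Y_1$ with the curves $H_j^\pm$ and $w=b_0$.

The complement of these curves is, by means of $w$, a bundle of two-spheres over $P\setminus\{a_1,\dots,a_4,b_0\}$. Its fundamental group is therefore generated by loops around the four points $a_j$. Such a loop is a meridian of both $H_j^+$ and $H_j^-$, so its order in $\G_3$ divides $5$ and $7$. Hence $\G_3$ is trivial, and $\G_2$, $\G_1$ and $\G$ are finite.
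\end{proof}

\begin{cor}
\label{corSC}
The manifold $X$ is closed and simply connected.
\end{cor}

\begin{proof}
It is a finite branched covering of $Y$. The fundamental group of the preimage of $Y\setminus D$ maps onto $\pi_1(X)$. That group is the kernel of $\pi_1(Y\setminus D)\to\G$, which is generated by the conjugates of the elements $\mu^m$. These lift to meridians of curves of $X$, which are null-homotopic in $X$.
\end{proof}

\section{The lift of a linear map}
\label{secLift}

Write points of $\C^2$ as $(q,p)\in\R^2\times\R^2$, with $q=(\re z,\re w)$ and $p=(\im z,\im w)$. For a positive integer $N$ consider the shears
\[
T_1(q,p)=(q+Np,p),\qquad T_2(q,p)=(q,p+Nq).
\]
They commute with $G$ and induce homeomorphisms of $Q$. Choose a torsion point of $E^2$ lying over $Q\setminus\Sigma$. Let $n_0$ be an even integer that annihilates this point and also $c,b_0,b_1,b_2$.

If $2n_0$ divides $N$, the shears preserve $\Sigma$ and fix the chosen base point. They then permute the finitely many subgroups of $\pi_1(Q\setminus\Sigma)$ of any given index. So there is a multiple $N_0$ of $2n_0$ for which both shears lift to $X^\circ$. For multiples $N$ of $N_0$ we use the powers of these lifts.

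A homeomorphism of $X^\circ$ that covers a homeomorphism of $(Q,\Sigma)$ extends to a homeomorphism of $X$. This is because the points of $X$ over a point of $\Sigma$ correspond to the germs of components of $X^\circ$ over its neighborhoods. We thus obtain a homeomorphism $f$ of $X$ covering $A=T_2T_1$. It preserves the flat volume.

\begin{teo}
\label{teoExp}
For every multiple $N$ of $N_0$, the homeomorphism $f$ is expansive.
\end{teo}

The map $A$ acts on each of $z$ and $w$ by the symmetric matrix $\left(\begin{smallmatrix}1&N\\N&N^2+1\end{smallmatrix}\right)$. Let its eigenvalues be $\lambda>1$ and $\lambda^{-1}$, with eigenvectors $e^{i\theta}$ and $ie^{i\theta}$.

In this section, a \emph{path} in $X$ or in a model is one whose projection is the image of a polygonal path $\gamma$ of $\C^2$. Let $\ell$, $\ell^u$ and $\ell^s$ be the Euclidean lengths of $\gamma$, $\re(e^{-i\theta}\gamma)$ and $\im(e^{-i\theta}\gamma)$. Then $\ell^u,\ell^s\leq\ell$. The map $f$ multiplies $\ell^u$ by $\lambda$ and $\ell^s$ by $\lambda^{-1}$, and it changes $\ell$ by a factor of at most $\lambda$. The length $\ell$ defines a distance $\dist$, which induces the topology of $X$.

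The proof of the theorem rests on the following property of the models.

\begin{lemma}
\label{lemBigon}
Let $\xi,\xi'$ be points of a model. Suppose that they are joined by paths with $\ell^u$ arbitrarily small, and also by paths with $\ell^s$ arbitrarily small. Then $\xi=\xi'$.
\end{lemma}

\begin{proof}
Multiplying the flat coordinates by a unit complex number only rotates the variables of the model. So we may assume that $\theta=0$. By a \emph{$u$-short} or \emph{$s$-short} path we mean a path from $\xi$ to $\xi'$ with $\ell^u$, respectively $\ell^s$, as small as needed. Along a $u$-short path, any continuous determination of a flat coordinate has almost constant real part. Along an $s$-short path it has almost constant imaginary part.

\emph{Model} (a). It is enough to consider one factor $\Pi_k$. The functions $|\re L|$ and $|\im L|$ take the same values at the two points. If $\re L\neq0$, both points lie in the same component of $\{\re L\neq0\}$, and similarly for $\im L$. These components are sectors of the $x$-plane of opening $2\pi/k\leq\pi$.

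A sector of one kind meets a sector of the other kind in at most one quadrant, on which $|\re L|$ and $|\im L|$ are coordinates. A sector of one kind contains exactly one ray on which the other function vanishes. Finally $L=0$ only at the origin. In every case the two points coincide.

\emph{Model} (b). The functions $\omega$, $|\re\zeta|$ and $|\im\zeta|$ take the same values at $\xi$ and $\xi'$.

Suppose first that $\re\zeta\neq0$ at $\xi$. Choose the sign of $\zeta$ there so that $\re\zeta\cdot\re\omega\geq0$. Along a $u$-short path, $\zeta$ and $\omega+\zeta$ then stay in one and the same open half-plane. We have $(u+\zeta)^2=2u(\omega+\zeta)\neq0$. The function $t=u/(u+\zeta)$ satisfies
\[
u=2t^2(\omega+\zeta),\qquad v=2(1-t)^2(\omega+\zeta),\qquad t(1-t)=\frac{\zeta}{2(\omega+\zeta)}.
\]
The last quotient avoids $(-\infty,0]$, and hence so do $t$ and $1-t$. This proves:
\begin{itemize}
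\item[$(*)$] along a $u$-short path the increments of $\arg u$ and $\arg v$ are less than $5\pi$ in absolute value. If $(u,v)$ takes the same value at both ends, the increments vanish, and so $\xi=\xi'$.
\end{itemize}
The same holds for $s$-short paths if $\im\zeta\neq0$.

Next we show that $(u,v)$ always takes the same value at $\xi$ and $\xi'$. There are two cases.

(i) Assume that $\re\zeta\neq0$ and $\im\zeta\neq0$. A $u$-short and an $s$-short path form a loop on which $xy\neq0$. Along this loop the increment of $\arg u$ is a multiple of $10\pi$, and that of $\arg v$ is a multiple of $14\pi$. By $(*)$ both are zero. So the roots $\alpha=\sqrt u$ and $\beta=\sqrt v$, continued along the two paths, reach the same final values.

Regard each of $\alpha\pm\beta$ as a point of $\Pi_4$. Its flat coordinate is $(\alpha\pm\beta)^2=2(\omega\pm\alpha\beta)$, and $\alpha\beta$ is a determination of $\zeta$. There are only finitely many possible final values, so the argument for model (a) applies. It shows that $\alpha\pm\beta$ return to their initial values. Hence so do $u$ and $v$.

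(ii) Otherwise $\zeta$ is real or imaginary, and by symmetry we assume it is real. Then $\zeta^2$ takes the same value at $\xi$ and $\xi'$. So does
\[
(u-v)^2=4(\omega+\zeta)(\omega-\zeta).
\]
If this value is zero we are done. If not, either both numbers $\omega\pm\zeta$ have non-zero imaginary part, or both are real and non-zero. So along short paths of one of the two kinds, each factor stays in an open half-plane. The product then avoids a closed ray from the origin, and $u-v$ stays in an open half-plane. Thus $u-v$ does not change sign. As $u+v=2\omega$, the claim follows.

If $\zeta\neq0$, we conclude by $(*)$. If $\zeta=\omega=0$, both points are the origin. Suppose finally that $\zeta=0\neq\omega$. By symmetry we may assume that $v=0$ and $\re\omega>0$. Along a $u$-short path $\re(\omega\pm\zeta)>0$, so $\re(u-v)$ never vanishes and remains positive. Hence $\re u>0$ on the whole path, and $x$ returns to its initial value. Since $y=0$ at both ends, $\xi=\xi'$.
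\end{proof}

\begin{proof}[Proof of Theorem~\ref{teoExp}]
Suppose that $f$ is not expansive. Replacing points by their iterates, we find $x_r\neq x_r'$ such that $\delta_r=\dist(x_r,x_r')\to0$ and
\[
\dist(f^nx_r,f^nx_r')\leq2\delta_r\quad\text{for all }n\in\Z.
\]
For $n\geq0$, pull back a path of length at most $3\delta_r$ between $f^nx_r$ and $f^nx_r'$. This gives a path from $x_r$ to $x_r'$ with
\begin{equation}
\label{eqShort}
\ell^u\leq3\lambda^{-n}\delta_r,\qquad \ell\leq3\lambda^n\delta_r.
\end{equation}
Negative times give paths satisfying the same bounds with $\ell^s$ in place of $\ell^u$.

Passing to a subsequence, assume that $x_r$ converges. Apply the dilation of factor $1/\delta_r$ in the model at the limit point, and let $\xi_r$ be the image of $x_r$.

If $\xi_r$ is unbounded then, along a subsequence, its distance to all singular curves but at most one tends to infinity. In that case, for each fixed radius and large $r$, the ball around $\xi_r$ is a ball of $\C^2$, or a ball of $\Pi_k\times\C$ centered at bounded distance from $\{0\}\times\C$. A translation brings its center into a bounded set. These identifications preserve $\ell^u$ and $\ell^s$.

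In all cases we may therefore assume that the rescaled points $x_r$ and $x_r'$ converge, in a fixed model, to points $\xi$ and $\xi'$ at distance one. For fixed $n$ the rescaled paths \eqref{eqShort} have bounded length, so they lie in that model when $r$ is large. Hence $\xi$ and $\xi'$ are joined by paths with $\ell^u\leq4\lambda^{-n}$, and by paths with $\ell^s\leq4\lambda^{-n}$, for every $n$. This contradicts Lemma~\ref{lemBigon}.
\end{proof}

Call \emph{box} an open subset of $X^\circ$ which, in flat coordinates, is the product of an unstable disc and a stable disc of $A$. Its discs in the two directions are called \emph{plaques}.

\begin{prop}
\label{propMix}
The map $f$ is topologically mixing and its periodic points are dense.
\end{prop}

\begin{proof}
The torsion points of $E^2$ of a given order determine a finite $f$-invariant subset of $X$. The union of these sets is dense.

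Two points of a stable plaque are asymptotic in the future, and two points of an unstable plaque are asymptotic in the past. By the Hopf argument in the form of \cite{Co}, for $\varphi\in L^2$ every weak accumulation point of $\varphi\circ f^n$ is constant along stable sets and along unstable sets, outside a null set. By Fubini's theorem it is almost everywhere constant on each box, and hence on the connected set $X^\circ$. So $f$ is mixing for the flat volume, which has full support.
\end{proof}

\section{The smooth model}
\label{secSmooth}

In Section~\ref{secStruct} we define a smooth structure on $X$ for which the flat volume is a smooth volume form. The rest of the section proves the following result.

\begin{teo}
\label{teoSmooth}
For a suitable $N$, the map $f$ is topologically conjugate to a $C^\infty$ volume-preserving diffeomorphism $g$ of $X$.
\end{teo}

\subsection{The smooth structure}
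\label{secStruct}

On $X^\circ$ we use flat coordinates. Near a point of a singular curve which is not a vertex, $X$ is an orthogonal product $\Pi_k\times\C$. On the first factor we use the area-preserving chart
\[
(\rho,\vartheta)\mapsto\sqrt{k/2}\;\rho\,e^{2i\vartheta/k},
\]
where $\rho$ and $\vartheta\in\R/k\pi\Z$ are the polar coordinates of the cone. These charts are compatible and make the flat volume smooth away from the vertices.

In the model at a vertex, the distance $\rho$ to the origin and the dilations are smooth away from the origin. So the punctured model is $S\times(0,\infty)$, with volume $\rho^3d\rho\wedge\sigma$, where $S=\{\rho=1\}$ and $\sigma$ is a volume form on $S$. The dilations act diagonally, with positive weights, on the variables $(x,y)$. Hence $S$ is homeomorphic to the three-sphere, and so diffeomorphic to it \cite{Moi}. By Moser's theorem \cite{Mos}, $(S,\sigma)$ is diffeomorphic to a round sphere with a constant multiple of its volume form. The cone over this diffeomorphism, suitably scaled, is a volume-preserving chart at the vertex.

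All these charts are bi-Lipschitz. So on $X^\circ$ the flat metric is uniformly equivalent to any smooth Riemannian metric of $X$.

\subsection{Non-linear shears}

Let $\A$ be the family of lines $\{L=\kappa\}$ in $\R^2$, where $\kappa\in\frac1{n_0}\Z$ and $L$ is one of the forms $t_1$, $t_2$, $t_2\pm t_1$. Their crossing points are called \emph{nodes}; they lie in $\frac1{2n_0}\Z^2$. The preimage of $\Sigma$ in $\C^2$ is a union of planes $l\times l'$, with $l$ and $l'$ parallel lines of $\A$.

\begin{lemma}
\label{lemPhi}
There are smooth maps $\Phi_r\colon\R^2\to\R^2$, $r\geq1$, which are gradients of convex functions, commute with integer translations and with sign changes of the coordinates, and satisfy:
\begin{enumerate}
\item on a strip around each $l\in\A$, the map $\Phi_r$ takes values in $l$ and factors through the orthogonal projection onto $l$;
\item given a point on no line of $\A$ (respectively, on exactly one line $l$), for all large $r$ the map $\Phi_r$ is the identity (respectively, the projection onto $l$) near that point.
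\end{enumerate}
In particular $\Phi_r$ is constant near each node, with that node as its value.
\end{lemma}

\begin{proof}
For small $\delta>0$ let $Z$ be the closed set formed by the nodes, the points of the lines at distance at least $\delta$ from the nodes, and the points at distance at least $\delta$ from the lines. The function
\[
K(p)=\tfrac12|p|^2-\tfrac12\dist(p,Z)^2=\sup_{p'\in Z}\bigl(\langle p,p'\rangle-\tfrac12|p'|^2\bigr)
\]
is convex. Each point of a line $l$ is within $\delta/2$ of $Z\cap l$. Since lines cross at angles of at least $\pi/4$, the set $Z\setminus l$ is at distance at least $\delta/\sqrt2$ from $l$. So for $p$ within $\delta/20$ of $l$, the nearest points of $Z$ lie on $l$.

Take orthonormal coordinates $(t,n)$ with $l=\{n=n_l\}$. On this strip $K=n_ln+K_1(t)$ for some function $K_1$. Convolve $K$ with a smooth radial probability density supported in the disc of radius $\delta/40$, and take the gradient. The result satisfies (1). It has the required symmetries, because $Z$ has them. Letting $\delta$ run through a sequence that tends to zero gives (2).
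\end{proof}

Put $\Phi=\sum_r\eta_r\Phi_r$, where the positive numbers $\eta_r$ have sum one and decrease rapidly. The rate will be fixed in Section~\ref{secReg}; in particular $\Phi$ will be smooth. The map $\Phi$ sends each line of $\A$ into itself. Its derivative is symmetric and non-negative, and it is positive definite off the lines. By (2), applied at a suitable point of the segment $[p,p']$,
\begin{equation}
\label{eqMono}
\langle\Phi(p)-\Phi(p'),p-p'\rangle>0\quad\text{if }p\neq p'.
\end{equation}
Define
\[
S_1(q,p)=(q+N\Phi(p),p),\qquad S_2(q,p)=(q,p+N\Phi(q)),\qquad \Psi=S_2S_1.
\]
These maps preserve volume and induce homeomorphisms of $Q$. They act on the family of planes $l\times l'$ exactly as $T_1$, $T_2$ and $A$ do. So they preserve $\Sigma$.

The maps $(1-\tau)\,\mathrm{id}+\tau\Phi$, $0\leq\tau\leq1$, have the same symmetries as $\Phi$, preserve the lines and satisfy \eqref{eqMono}. They give isotopies of $(Q,\Sigma)$ from $T_i$ to $S_i$. Lifting these isotopies, we obtain homeomorphisms $\tilde S_1,\tilde S_2$ of $X$. Let $g=\tilde S_2\tilde S_1$.

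\begin{lemma}
\label{lemConj}
There is a homeomorphism $\tilde h$ of $X$, preserving $X^\circ$, with $\tilde hg=f\tilde h$. It covers a conjugacy $h$ from $\Psi$ to $A$.
\end{lemma}

\begin{proof}
The map $\Psi-A$ is periodic and $A$ is hyperbolic. So there is a unique continuous $h\colon\C^2\to\C^2$ with $h-\mathrm{id}$ periodic and $h\Psi=Ah$, and it depends continuously on $\Psi$ \cite{Fr}. By uniqueness it commutes with $G$. It is onto, being at bounded distance from the identity.

The set of pairs $(q,p),(q',p')$ with the same image under $h$ is $\Psi$-invariant, and compact modulo simultaneous integer translations. By \eqref{eqMono}, $\Psi$ strictly increases $\langle q-q',p-p'\rangle$ on pairs of distinct points. So on this set the maximum and the minimum of that function are attained on the diagonal. The function therefore vanishes on the set, which must be the diagonal. Thus $h$ is a homeomorphism.

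Suppose that $x$ lies on a plane $l\times l'$. Then $\Psi^n(x)$ lies on $A^n(l\times l')$ for every $n$. So $A^nh(x)$ stays at bounded distance from $A^n(l\times l')$. By hyperbolicity in the quotient direction, $h(x)\in l\times l'$. Hence $h$ maps each of these planes onto itself, and it induces a homeomorphism of $(Q,\Sigma)$.

The same holds for every value of $\tau$, and $h=\mathrm{id}$ for $\tau=0$. Lift this isotopy to $X^\circ$, starting from the identity. By uniqueness of lifts the conjugacy equation holds for all $\tau$. At $\tau=1$ we get $\tilde h$, which extends to $X$.
\end{proof}

\subsection{Regularity}
\label{secReg}

\begin{proof}[Proof of Theorem~\ref{teoSmooth}]
We show that $\tilde S_1$ is smooth; the case of $\tilde S_2$ is symmetric. This is clear on $X^\circ$. Let $x$ be another point, choose a point of $\C^2$ above $\pi(x)$, and let $C$ be the model at $x$. The singular curves of $C$ lie over the planes $l\times l'$ of the preimage of $\Sigma$ that pass through the chosen point. Take a node $p^*$ belonging to all the corresponding lines $l'$. Consider the vector fields
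\[
W_r(q,p)=(\Phi_r(p)-p^*,0).
\]
They are invariant under the reflections that fix the chosen point.

By Lemma~\ref{lemPhi}(1), near each of these planes $W_r$ is parallel to the plane and independent of the normal coordinates. So in a chart $\Pi_k\times\C$, close to the singular curve, it is a smooth field on the second factor. If $x$ is a vertex, then $W_r$ vanishes near $x$. Hence each $W_r$ lifts to a smooth vector field on $C$.

Only countably many pairs $(C,p^*)$ are needed, and they do not depend on $N$. By a diagonal argument we choose the $\eta_r$ so that $W=\sum_r\eta_rW_r$ converges, with all derivatives, on compact subsets of each of these models. The time-$N$ map of $W$ is then smooth on $C$. It covers $S_1$, up to translation by the integer vector $Np^*$.

Consequently the germ of $\tilde S_1$ at $x$ is this time-$N$ map, followed by a germ of isomorphism of branched coverings over the identity of $Q$. If $x$ is not a vertex, the latter germ is a product of isometries of $\Pi_k$ and $\C$. It is therefore smooth in our charts.

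At the vertices there are finitely many such germs. They commute with the local flows of $W$, which are lifts of local flows on $Q$. So some power of $\tilde S_1$ coincides with a time map of $W$ near every vertex. Passing to this power amounts to replacing $N$ by a multiple.

For a suitable $N$, then, $\tilde S_1$ and $\tilde S_2$ are smooth homeomorphisms that preserve a smooth volume form. Hence they are diffeomorphisms. Lemma~\ref{lemConj} completes the proof.
\end{proof}

\section{Dynamical properties of the diffeomorphism}
\label{secDyn}

By Theorem~\ref{teoExp}, Proposition~\ref{propMix} and Theorem~\ref{teoSmooth}, the diffeomorphism $g$ is expansive and topologically mixing, and its periodic points are dense. In view of Corollary~\ref{corSC}, the next result completes the proof of the Main Theorem.

\begin{teo}
The hyperbolic periodic points of $g$ are dense. With respect to volume, $g$ has non-zero Lyapunov exponents and is Bernoulli.
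\end{teo}

\begin{proof}
The quadratic form $J=\langle dq,dp\rangle$ has signature $(2,2)$ and is $G$-invariant, so it is defined on $X^\circ$. The map $\Psi$ is symplectic, and its derivative does not decrease $J$. It increases $J$ on every non-zero vector at the points where neither $p$ nor $q+N\Phi(p)$ lies on a line of $\A$. These points form an open set of full measure, which determines an open dense set $O\subset X^\circ$.

By Wojtkowski's theorem \cite{Wo}, a smooth symplectic map with these monotonicity properties has non-zero exponents almost everywhere. Two are positive and two negative. Since the flat metric is equivalent to a smooth one, $g$ has the same exponents as $\Psi$.

Let $o\in O$ be a periodic point. The derivative of the return map at $o$ strictly increases $J$, so it has no eigenvalue of modulus one. Thus $o$ is hyperbolic, with $J$ positive definite on $E^u(o)$ and negative definite on $E^s(o)$. Both spaces have dimension two. As $O$ is open and dense, such points are dense. By monotonicity, $J$ is positive definite on all tangent planes of $W^u(o)$.

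For ergodicity we use the criterion of \cite[Theorem A]{RHTU}. Let $\Lambda^s$ be the set of points whose Pesin stable manifold meets the unstable manifold of the orbit of $o$ transversally, and define $\Lambda^u$ symmetrically. The criterion says that if both sets have positive volume, then they agree up to a null set and $g$ is ergodic on them. We show that they have full volume.

The set $\tilde h(W^u(o))$ contains the union of the iterates of an unstable plaque through $\tilde h(o)$, under the power of $f$ that fixes this point. This union is the lift to $X^\circ$ of an entire unstable plane. So it contains every unstable plaque that it meets. It is also dense: the forward iterates of a box around $\tilde h(o)$ come arbitrarily close to it, and $f$ is topologically mixing.

Almost every point of $X^\circ$ has a two-dimensional local Pesin stable manifold $M\subset X^\circ$. The lengths of curves in $M$ tend to zero under iteration. Hence, if $M$ is small enough, $\tilde h$ maps it into a stable plaque. By invariance of domain the image is open in that plaque. It follows that $W^u(o)$ meets $M$.

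The tangent vectors of $M$ tend to zero under forward iteration, so $J\leq0$ on them. The intersection is therefore transverse. Thus $\Lambda^s$ has full volume, and by symmetry so does $\Lambda^u$.

The argument applies to every power of $g$, so all powers are ergodic. By Pesin's theorem \cite{Pe}, a smooth measure with non-zero exponents that is ergodic for all powers of the map is Bernoulli.
\end{proof}

\begin{cor}
For every $k\geq1$, some closed simply connected manifold of dimension $4k$ carries a $C^\infty$ volume-preserving Bernoulli expansive diffeomorphism.
\end{cor}

\begin{proof}
Take the product of $k$ copies of $g$.
\end{proof}

\begin{cor}
Some closed five-manifold with infinite cyclic fundamental group carries a smooth volume-preserving ergodic flow, without equilibrium points, that is expansive in the sense of Bowen and Walters.
\end{cor}

\begin{proof}
Take the suspension of $g$. Suspensions of expansive homeomorphisms are expansive flows \cite{BW}.
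\end{proof}

So Paternain's theorem does not extend to dimension five, even for conservative transitive flows. We close by pointing out two limits of the construction.

\begin{obs}
The diffeomorphism $g$ is not Anosov: it is tangent to the identity at the vertices. The existence of Anosov diffeomorphisms on simply connected manifolds is not decided here.
\end{obs}

\begin{obs}
The manifold $X$ is a branched covering of $Q$ of very large degree, and it is not a sphere. Our method does not show which simply connected manifolds carry transitive expansive maps. In particular, it gives no example on a sphere or in odd dimension.
\end{obs}

\end{document}
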